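\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sep}{{\rm sep}}
\newcommand{\ur}{{\rm ur}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Zero-one laws for Nielsen equivalence]
{Zero-one laws for Nielsen equivalence in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a finite simple group of Lie type of bounded rank over $\FF_q$, other than a Suzuki or Ree group. We prove that, outside a set of density $O(q^{-\delta})$, the generating pairs of $S$ are classified up to Nielsen equivalence by their commutator, computed in the Schur cover and taken up to conjugacy and inversion. So once a typical value of the commutator is fixed, every Nielsen-invariant property of pairs has probability close to 0 or 1. This gives an analogue, for typical commutators and in every rank and characteristic, of the giant orbit found by Bourgain, Gamburd and Sarnak on the Markoff surface.

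As an application, we show that if $S$ is not of type $A_1$, then for every genus $g\ge 2$ and any prescribed branching classes, the mapping class group has an orbit containing almost all representations of the surface group in $S$ with a given lifting invariant. Transitivity theorems of this kind were known when $g$ is large in terms of $|S|$.

The proofs use the geometry of reductive groups, the Lefschetz theorem for fundamental groups, and character estimates.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group of rank $r$ defined over $\FF_q$, let $G(q)$ be its group of rational points, and put $S=G(q)/Z(G(q))$. For large $q$ the groups $S$ are the finite simple groups of Lie type, twisted or untwisted, other than the Suzuki and Ree groups. Guralnick, Liebeck, L\"ubeck and Shalev \cite{GLLS} proved that a random tuple from an irreducible subvariety of $G^n$ generates $G(q)$ with probability tending to 0 or 1. Generation is just one of the properties of a tuple that are preserved by Nielsen moves. In this paper we prove zero-one laws for all such properties at once, for pairs with a given commutator and for representations of surface groups.

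Two $n$-tuples in $S$ are \emph{Nielsen equivalent} if they lie in the same orbit of $\Aut(F_n)$ on $\Hom(F_n,S)=S^n$. For $n\ge 3$, theorems of Gilman and Evans, combined with random generation by pairs, show that almost all $n$-tuples are equivalent (see \cite[\S 6]{Lub}). For $n=2$ this is false. Given $x,y\in S$, write $[x,y]\in G(q)$ for the commutator $x^{-1}y^{-1}xy$ of any lifts of $x$ and $y$. By a theorem of Nielsen, the conjugacy class of $[x,y]^{\pm1}$ depends only on the Nielsen class of $(x,y)$. The basic question is whether there are any other invariants. The corresponding question for surface groups asks for the orbits of the mapping class group, or equivalently for the topological types of actions of $S$ on surfaces. The following is known.

\begin{itemize}
\item[(1)] \cite{GP,GS} The number of Nielsen classes of generating pairs of a finite simple group tends to infinity with the order of the group. The proofs count values of the commutator, and so give only lower bounds.

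\item[(2)] \cite{MW,BGS,Ch} McCullough and Wanderley conjectured that the commutator is a complete invariant for $SL_2(q)$. For $q$ prime and commutator of trace $-2$, Bourgain, Gamburd and Sarnak produced a giant orbit with a very small complement, and Chen then proved transitivity on Markoff triples for all large primes. See \cite{Mar} for further progress on $SL_2(p)$.

\item[(3)] \cite{Liv,DT} If the genus $g$ is large in terms of $S$, the orbits of the mapping class group on the surjections from the closed surface group onto $S$ correspond to the elements of $H_2(S,\ZZ)$.

\item[(4)] \cite{Go,PX} When $S$ is replaced by a compact connected Lie group, the mapping class group of a closed surface, or of a one-holed torus, acts ergodically on the components of the relevant representation spaces.
\end{itemize}

To our knowledge, no result like (2) was available for any family of rank at least 2, and none like (3) in a fixed small genus. The proofs in (2) take place on a cubic surface, where two Nielsen moves act along two pencils of conics and a conic of one pencil meets every conic of the other. In general the surface is replaced by a variety of dimension $\dim G-r$ and the conics by tori of dimension $r$, so that two of them almost never meet.

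Here is our main result. Throughout, $\delta$ denotes a positive constant, which may decrease from one occurrence to the next. Unless we say otherwise, $\delta$ and all implied constants depend only on $r$. There is no restriction on the characteristic.

\begin{theorem}\label{pairs}
There is a set $\cU\subseteq S^2$ of generating pairs, invariant under $\Aut(F_2)\times\Aut(S)$ and of size $(1-O(q^{-\delta}))|S|^2$, such that for $(x,y),(x',y')\in\cU$ the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $(x,y)$ and $(x',y')$ are Nielsen equivalent;
\item[{\rm (ii)}] $[x',y']$ is conjugate in $G(q)$ to $[x,y]$ or to $[x,y]^{-1}$.
\end{itemize}
Moreover, pairs in $\cU$ with equal commutators lie in the same orbit of the group generated by the two moves
\[
\tau_1:(x,y)\mapsto(x,xy),\qquad \tau_2:(x,y)\mapsto(yx,y).
\]
\end{theorem}

This yields the promised zero-one law. It also shows that the method of (1) accounts for all the Nielsen classes outside a negligible set of pairs.

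\begin{corollary}\label{law}
{\rm (i)} All but $O(q^{-\delta}|G(q)|)$ elements $w\in G(q)$ have the following property: for every Nielsen-invariant subset $B$ of $S^2$, the proportion of pairs with commutator $w$ that lie in $B$ is either $O(q^{-\delta})$ or $1-O(q^{-\delta})$.

{\rm (ii)} The number of Nielsen classes in $\cU$ is $1-O(q^{-\delta})$ times the number of conjugacy classes of $G(q)$ up to inversion.
\end{corollary}

Next we consider surfaces. Let $g\ge2$ and $n\ge0$, and let $C_1,\dots,C_n$ be conjugacy classes of $G(q)$. Define
\[
X=\{(c_1,\dots,c_n,a_1,b_1,\dots,a_g,b_g)\in \textstyle\prod_j C_j\times S^{2g}:\ c_1\cdots c_n[a_1,b_1]\cdots[a_g,b_g]=1\}.
\]
Let $\cM$ be the group of automorphisms of the free group on the letters $c_j,a_i,b_i$ which fix the above word and the conjugacy class of each $c_j$. This is the pure mapping class group of a surface of genus $g$ with $n$ punctures and one boundary component, and it acts on $X$.

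\begin{theorem}\label{surf}
Assume that $r\ge2$. Then $\cM$ has an orbit on $X$ of size $(1-O(q^{-\delta}))|X|$, consisting of tuples that generate $S$. The implied constant depends only on $r$, $g$ and $n$.
\end{theorem}

Liebeck and Shalev \cite{LSf} proved that almost all homomorphisms from a Fuchsian group of genus at least 2 to $S$ are surjective. Theorem \ref{surf} says that, in bounded rank and for given lifted branching data, almost all of them are one and the same up to the mapping class group.

Now let $\pi_g$ be the fundamental group of the closed surface of genus $g$. A homomorphism $\pi_g\to S$ has the \emph{lifting invariant} $\prod_i[a_i,b_i]\in Z(G(q))$, and $Z(G(q))\cong H_2(S,\ZZ)$ for large $q$. Taking $n=1$ and $C_1$ central in Theorem \ref{surf} gives a version of (3) that holds in every genus.

\begin{corollary}\label{closed}
Fix $g\ge2$ and $r\ge2$. Two random homomorphisms $\pi_g\to S$ with any given lifting invariant differ by an orientation-preserving automorphism of $\pi_g$ with probability $1-O(q^{-\delta})$.
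\end{corollary}

\noindent\textbf{Remarks} (1) Theorem \ref{surf} fails for $S=PSL_2(q)$ with $q$ odd, $g=2$ and $n=0$. Indeed, the hyperelliptic involution is central in the mapping class group of the closed surface, and it acts on a typical representation as conjugation by the matrix $a_1b_1-b_1a_1$. The determinant of this matrix is $2-\tr[a_1,b_1]$, so the quadratic character of that element is an extra invariant. A real analogue of it appears in \cite{MaW}.

\noindent (2) We do not claim that the exceptional sets in Theorems \ref{pairs} and \ref{surf} contain no generating tuples, and we prove nothing about alternating groups or groups of unbounded rank.

\vspace{2mm}
As Remark (1) illustrates, over a finite field an invariant may come from a finite cover of a variety as well as from a function on it. The main step in the paper is to exclude both possibilities for pairs. Let $H$ be a connected reductive group over an algebraically closed field $k$, with maximal torus $T$ and root system $\Phi$. We assume that
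\begin{equation}\tag{$*$}
X^*(T)/\ZZ\Phi \ \hbox{ and }\ X_*(T)/\ZZ\Phi^\vee\ \hbox{ are torsion-free},
\end{equation}
as is the case for $GL_n$. Let $(x,y)$ be the generic point of $H^2$, put $w=[x,y]$, and define
\[
K=k(x,y),\qquad K_1=k(x,w),\qquad K_2=k(y,w),\qquad K_0=k(w).
\]

\begin{theorem}\label{geom}
The extension $K/K_0$ is regular, and
\begin{itemize}
\item[{\rm (i)}] $K_1\cap K_2=K_0$;
\item[{\rm (ii)}] $KK_1^\sep\cap KK_2^\sep=KK_0^\sep$ inside a separable closure of $K$.
\end{itemize}
\end{theorem}

We prove this by induction on the semisimple rank. When $x$ is sent to infinity along the centralizer of $y$, the problem degenerates to the same problem for a Levi subgroup. By induction, an invariant function or cover then descends to an ample divisor in a product of two flag varieties, and the Lefschetz theorem shows that it is trivial.

Several ideas in the deduction of the other results have precedents. Replacing the powers of a Dehn twist by a torus, and building a surface from one-holed tori, are features of \cite{Go,PX}. Working first with elements that generate their centralizers is the idea of the ``cage'' in \cite{BGS}. Our treatment of chains is modelled on an argument of Koll\'ar \cite{Ko}, and passing from the Lang--Weil estimate to expansion is in the spirit of \cite{Tao}.

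There are three more sections. Section 2 collects the lemmas on commutators, flags and characters. Theorems \ref{geom} and \ref{pairs} and Corollary \ref{law} are proved in Section 3, and Theorem \ref{surf} in Section 4.

\section{Preliminary results on commutators and flags}

In Sections 2.1 and 2.2, $H$ is a reductive group over $k$ satisfying $(*)$. This condition passes to Levi subgroups. It implies that the derived group $H'$ is simply connected, that $k[H^2]$ is factorial, and that every root has non-zero differential on ${\rm Lie}(T)$. We fix a system of positive roots, with corresponding maximal unipotent subgroup $U$. We write $e_\beta$ for root vectors, put $\mathsf h_\beta=[e_\beta,e_{-\beta}]$, and let $\mathfrak u$ and $\mathfrak u^-$ be the sums of the positive and of the negative root spaces. Group elements act on Lie algebras by the adjoint representation, and $x^y=y^{-1}xy$.

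\subsection{Commutators}

Define maps on $H^2$ by $\pi_1(x,y)=(x,[x,y])$ and $\pi_2(x,y)=(y,[x,y])$. Since $[x,y]=x^{-1}x^y=(y^x)^{-1}y$, their fibres through $(x,y)$ are
\[
\{x\}\times C_H(x)y\qquad\hbox{and}\qquad C_H(y)x\times\{y\}.
\]
The generic fibres are torsors under tori, so $K/K_1$ and $K/K_2$ are regular extensions.

\begin{lemma}\label{smooth}
Every regular element of $H'$ is the image of a point at which the commutator map $H^2\to H'$ is smooth.
\end{lemma}

\begin{proof}
Let $u^-$ be the product of the root elements $x_{-\beta}(1)$ over the simple roots $\beta$. Then $Uu^-U=U\dot cU$ for a representative $\dot c$ of a Coxeter element. This set contains Steinberg's cross-section, so it meets every regular class of $H'$ \cite[1.4]{St}. It therefore suffices to treat elements $u^-u$ with $u\in U$.

Take a regular element $t\in T\cap H'$, and put $y=tu$ and $y'=t(u^-)^{-1}$. Both are conjugate to $t$, so $y'=y^x$ for some $x\in H'$, and then $[x,y]=u^-u$. Let $\mathfrak h'={\rm Lie}(H')$. Up to translation, the image of the differential at $(x,y)$ is $\mathfrak m=(1-x)\mathfrak h'+(1-y)\mathfrak h'$, and this contains $(1-y')\mathfrak h'$. Now $(1-y)\mathfrak u=\mathfrak u$ and $(1-y')\mathfrak u^-=\mathfrak u^-$, while $(1-y')e_\beta\equiv\pm\mathsf h_\beta$ modulo $\mathfrak u+\mathfrak u^-$ for $\beta$ simple. As $H'$ is simply connected, $\mathfrak m=\mathfrak h'$.
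\end{proof}

\begin{lemma}\label{divs}
Let $D$ be a prime divisor of $H^2$ whose valuation is non-trivial on both $K_1$ and $K_2$. Then $D$ has an equation in $k[H^2]\cap K_1\cap K_2$.
\end{lemma}

\begin{proof}
Let $F$ be an equation of $D$. By hypothesis $F$ has no zero on the generic fibre of $\pi_1$. A unit on a torus is a multiple of a character, so there is $\mu\in X^*(T)$ with
\[
F(gt_0g^{-1},\,gtg^{-1}y)=\mu(t)\,F(gt_0g^{-1},y)\qquad(g,y\in H,\ t_0,t\in T).
\]
Replacing $(g,t_0,t)$ by $(gn,t_0^n,t^n)$ for $n\in N_H(T)$ shows that $\mu$ is fixed by the Weyl group. So $\mu$ extends to a character of $H$, and $F/\mu(y)\in K_1$. In the same way $F/\mu'(x)\in K_2$ for a character $\mu'$ of $H$. Then $F/(\mu(y)\mu'(x))$ is the required equation.
\end{proof}

\subsection{Flags}

Suppose that $H$ is not a torus, and fix a simple root $\alpha$. Let $P^\pm=LU^\pm$ be the corresponding pair of opposite maximal parabolic subgroups. Choose $\omega\in X^*(T)$ with $\langle\omega,\alpha^\vee\rangle=1$ which vanishes on the other simple coroots. Let $v$ be a highest weight vector in the irreducible module of highest weight $\omega$, and let $\phi$ be the dual weight vector. Put $\Delta(g)=\phi(gv)$, so that $\Delta(u_-mu_+)=\omega(m)$ for $u_\pm\in U^\pm$ and $m\in L$. The divisor of $\Delta$ is the closure of $P^-s_\alpha P^+$, with multiplicity one. It is normal, since Schubert varieties are normal \cite{RR}.

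Let $\cF=H/P^+\times H/P^-$, and define
\[
Y=\{(g_+P^+,g_-P^-,w)\in\cF\times H':\ \Delta(g_-^{-1}wg_+)=\Delta(g_-^{-1}g_+)\}.
\]
This hypersurface is flat over $\cF$. The opposite pairs form an open orbit $H/L$ in $\cF$, and the fibre of $Y$ over its base point is $U^-L'U^+$. The remaining pairs form an irreducible divisor, over which the fibres are translates of $\{\Delta=0\}\cap H'$. Hence $Y$ is irreducible, and its non-opposite part is a prime divisor $D_0$.

\begin{lemma}\label{simply}
The geometric generic fibre $\bar Y$ of $Y\to H'$ is an irreducible normal projective variety. Its function field has no proper finite separable extension that is unramified in codimension one.
\end{lemma}

\begin{proof}
If $\alpha$ is an isolated node of the Dynkin diagram, then $\bar Y$ is the graph in ${\mathbb P}^1\times{\mathbb P}^1$ of the invertible $2\times2$ matrix $w-1$, and the result is clear. So assume that $\alpha$ has a neighbour. Then $m=\dim H/P^+\ge2$.

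We claim that the locus $\Sigma$ where $Y\to H'$ is not smooth has codimension at least 3 in $Y$. At a point of $\Sigma$, for all $\xi\in{\rm Lie}(H)$,
\begin{equation}\label{crit}
\phi\big(\xi g_-^{-1}(w-1)g_+v\big)=0\qquad\hbox{and}\qquad \phi\big(g_-^{-1}(w-1)g_+\xi v\big)=0.
\end{equation}

For opposite pairs we may take $g_\pm=1$ and $w=n_-ln_+\in U^-L'U^+$. The first equation then gives $\phi(e_\beta n_-v)=0$ for the roots $\beta$ of $U^+$. The left side is $\pm\langle\omega,\beta^\vee\rangle$ times the $(-\beta)$-coordinate of $n_-$, plus a polynomial in coordinates of smaller height. At least two coroots satisfy $\langle\omega,\beta^\vee\rangle=1$, so we get two independent conditions on $n_-$. Likewise we get two on $n_+$, and this part of $\Sigma$ has codimension at least 4.

Now fix any $g_\pm$. The map $w\mapsto g_-^{-1}wg_+v$ is a fibration of $H'$ over $\hat C\setminus\{0\}$, where $\hat C=Hv\cup\{0\}$ is a closed cone of dimension $m+1$. The first equation in (\ref{crit}) confines this vector to one fibre of the linear map on $\hat C$ given by $v'\mapsto(\xi\mapsto\phi(\xi v'))$. A vector $gv$ lies in the zero fibre only if $\Delta$ and its differential both vanish at $g$. By normality the zero fibre has codimension at least 3 in $\hat C$, and by homogeneity so does every fibre. Hence $\Sigma\cap D_0$ has codimension at least 4 in $\cF\times H'$, and the claim follows.

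Thus $\bar Y$ is an ample divisor in $\cF$ which is regular in codimension 2. In particular it is connected and normal. By the purity theorems for regular schemes and for complete intersections \cite[X.3.4]{SGA2}, an extension as in the statement comes from a finite \'etale cover of $\bar Y$. Since $\dim\cF\ge4$, the Lefschetz theorem \cite[XII.3.5]{SGA2} identifies the \'etale fundamental group of $\bar Y$ with that of $\cF$, which is trivial.
\end{proof}

Let $L^\circ$ be the set of elements of $L$ having no eigenvalue 1 on ${\rm Lie}(H)/{\rm Lie}(L)$. Define $\tilde X=(H\times H\times L^\circ)/L$, where $L$ acts by right multiplication on the first two factors and by conjugation on the third. There is an \'etale map $\tilde X\to H^2$ given by
\[
(g_+,g_-,m)\mapsto(x,y)=(g_+g_-^{-1},\ g_+mg_+^{-1}).
\]
It is the pullback of $H\times^LL^\circ\to H$ along $(x,y)\mapsto y$. Here $y^x=g_-mg_-^{-1}$, so $g_-^{-1}[x,y]g_+=(g_-^{-1}g_+)^m$. Consequently we have a morphism
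\[
\pi:\tilde X\to Y,\qquad(g_+,g_-,m)\mapsto(g_+P^+,\,g_-P^-,\,[x,y]).
\]

We need coordinates for $\pi$. A point of $\tilde X$ above the opposite pair $(hP^+,hP^-)$ is uniquely of the form $(hu_+,\,hu_-x_L^{-1},\,y_L)$, with $u_\pm\in U^\pm$, $x_L\in L$ and $y_L\in L^\circ$. Define $n_\pm\in U^\pm$ by $u_+y_Lu_+^{-1}=y_Ln_+$ and $u_-y_L^{x_L}u_-^{-1}=y_L^{x_L}n_-^{-1}$. As $y_L\in L^\circ$, the maps $u_\pm\mapsto n_\pm$ are automorphisms of the varieties $U^\pm$. Writing $l=[x_L,y_L]$, we obtain
\begin{equation}\label{coord}
x=h\,u_+x_Lu_-^{-1}\,h^{-1},\qquad y=h\,y_Ln_+\,h^{-1},\qquad w=h\,n_-l\,n_+\,h^{-1}.
\end{equation}
So above the opposite pairs, $\pi$ is the map
\begin{equation}\label{levi}
H\times^L(U^-\times U^+\times L\times L^\circ)\longrightarrow H\times^L(U^-\times U^+\times L')
\end{equation}
induced by the commutator map of $L$.

\begin{lemma}\label{hits}
The image of the smooth locus of $\pi$ contains the generic point of every prime divisor of $Y$.
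\end{lemma}

\begin{proof}
This image is open. By (\ref{levi}) and Lemma \ref{smooth} for $L$, it contains every point of $Y\setminus D_0$ at which $l$ is regular, because $y_L$ can be moved into $L^\circ$ by a central element of $L$. The irregular elements have codimension at least 3 in $L'$ \cite[1.3]{St}. So it remains to find one smooth point above $D_0$.

Fix the pair $(P^+,s_\alpha P^-)\in\cF$. Let $m=t\in T$ be regular and $g_-=\dot s_\alpha$, and choose $g_+\in U$ so that $y=tu$ with $u$ regular unipotent. Put $y'=y^x=s_\alpha(t)$. Then $\dot s_\alpha^{-1}w\in P^-s_\alpha P^+$, so $w$ is a smooth point of the fibre of $Y\to\cF$. As $\tilde X\to\cF$ is smooth, it suffices to show that the differential of $w=y'^{-1}y$ along the fibre of $\tilde X\to\cF$ has rank at least $\dim H'-1$.

We translate the image of this differential into ${\rm Lie}(H')$. Varying $g_-$ contributes $(1-y')\dot s_\alpha{\rm Lie}(P^-)$, which contains $e_{-\beta}$ for all positive $\beta\ne\alpha$. Varying $g_+$ contributes $(1-y){\rm Lie}(P^+)$. This contains $\mathfrak u$, and for simple $\beta\ne\alpha$ it contains $(1-y)e_{-\beta}$, which is a non-zero multiple of $\mathsf h_\beta$ modulo $\mathfrak u+ke_{-\beta}$. Finally, varying $t$ in a direction $\eta$ contributes $d\alpha(\eta)\mathsf h_\alpha$ modulo $\mathfrak u$. Since $d\alpha\ne0$, we have the required rank.
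\end{proof}

We let $h$ range over $U^-U^+$, which parametrizes an open subset of $\cF$. At the generic point of $\tilde X$, put $R=k(h,n_-,n_+)$ and
\[
\kappa=R(x_L,y_L),\qquad\kappa_1=R(x_L,l),\qquad\kappa_2=R(y_L,l),\qquad\kappa_0=R(l).
\]
These are the fields $K,K_1,K_2,K_0$ for the group $L$ over the ground field $R$. We have $\kappa=k(\tilde X)\supseteq K$ and $\kappa_0=k(Y)$, and $K_2\subseteq\kappa_2$ by (\ref{coord}). The field $K_1$ is not contained in $\kappa_1$, since $u_\pm$ depend on $y_L$. The next lemma says that this dependence disappears at infinity.

\begin{lemma}\label{degen}
There is an embedding $K\to\kappa((\eps))$ which restricts to the inclusion on $K_2$, and which maps $K_1$ into a closed subfield containing $\eps$ whose residue field is $\kappa_1$.
\end{lemma}

\begin{proof}
Let $\cO=\kappa[[\eps]]$; all congruences are modulo $\eps$. Take a cocharacter of $Z(L)$ that pairs negatively with $\alpha$, and let $\lambda$ be its value at $\eps$. Then $u\mapsto\lambda u\lambda^{-1}$ is a contraction of $U^-(\cO)$, and $u\mapsto\lambda^{-1}u\lambda$ is a contraction of $U^+(\cO)$. Replace $x_L$ by $\lambda x_L$ in (\ref{coord}). This leaves $u_\pm$, $y$ and $w$ unchanged, and the new pair $(x,y)$ is still generic. It defines the embedding. We now have
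\[
h^{-1}xh=\lambda g_0,\qquad\hbox{where }g_0=(\lambda^{-1}u_+\lambda)x_Lu_-^{-1}\equiv x_Lu_-^{-1}.
\]

First we conjugate $\lambda g_0$ into $L$. For $u\in U^-(\cO)$ with $u\equiv1$, write $g_0u=u_1mu_2$ with $u_1\in U^-(\cO)$, $m\in L(\cO)$ and $u_2\in U^+(\cO)$. Then $m\equiv x_L$ and $u_2\equiv1$. The contraction $u\mapsto\lambda u_1\lambda^{-1}$ has a fixed point $u$, and for it $u^{-1}\lambda g_0u=\lambda mu_2$. Next, the contraction $u'\mapsto u_2^{-1}(\lambda m)^{-1}u'\lambda m$ of $U^+(\cO)$ has a fixed point $u'\equiv1$. With $\gamma=uu'\equiv 1$ we obtain
\[
x=(h\gamma)\,\lambda m\,(h\gamma)^{-1},\qquad x^y=(y^{-1}h\gamma)\,\lambda m\,(y^{-1}h\gamma)^{-1}.
\]

Now $h\gamma\equiv h$ and $y^{-1}h\gamma\equiv hn_+^{-1}y_L^{-1}$. So there is an $\cO$-point $h'\equiv h$ of $U^-U^+$ such that $h'^{-1}h\gamma\in P^-(\cO)$ and $h'^{-1}y^{-1}h\gamma\in P^+(\cO)$. The Levi components of these two elements are congruent to $1$ and to $y_L^{-1}$. It follows that
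\[
h'^{-1}xh'=\lambda x_L'(n_-')^{-1},\qquad h'^{-1}x^yh'=\lambda(x_L')^{y_L'}n_+',
\]
where $x_L'\equiv x_L$ and $y_L'\equiv y_L$ lie in $L(\cO)$, and $n'_\pm$ are points of $U^\pm$. Thus $h'^{-1}wh'=n_-'l'n_+'$ with $l'=[x_L',y_L']$. The left side is congruent to $n_-ln_+$, so $n'_\pm$ are integral and $n_\pm'\equiv n_\pm$.

Let $V$ be the irreducible $k$-variety with generic point $(h,n_-,n_+,x_L,l)$, so that $k(V)=\kappa_1$. Then $(h',n_-',n_+',x_L',l')$ is an $\cO$-point of $V$ which reduces to the generic point. It therefore defines an embedding $\iota:\kappa_1\to\cO$ lifting the inclusion $\kappa_1\subseteq\kappa$. Both $x$ and $w$ are defined over $\iota(\kappa_1)((\eps))$, as required.
\end{proof}

\subsection{Characters}

Let $k(G(q))$ be the number of conjugacy classes of $G(q)$, and let $\zeta(s)=\sum_\chi\chi(1)^{-s}$, the sum being over the irreducible characters. We use the following facts, valid for large $q$.

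\begin{itemize}
\item[(C1)] If $\chi\ne1$ and $t$ is not central, then $|\chi(t)|=O(q^{-1/2}\chi(1))$ \cite{Gl}.
\item[(C2)] If $\chi\ne1$, then $\chi(1)^{-1}=O(q^{-r})$ \cite{LaS}.
\item[(C3)] For fixed $s>2/(r+1)$, $\zeta(s)$ is bounded. This follows from \cite[Theorem 1.1]{LSd}, as the Coxeter number is at least $r+1$.
\item[(C4)] $k(G(q))=q^r+O(q^{r-1})$ \cite{FG}.
\end{itemize}

We write $\EE$ for an average over uniformly distributed variables. Let $\nu(w)$ be the number of pairs in $G(q)^2$ with commutator $w$, divided by $|G(q)|$. By Frobenius, $\nu=\sum_\chi\chi/\chi(1)$. Hence
\begin{equation}\label{nu}
\nu\le k(G(q)),\qquad\EE(\nu-1)^2=\zeta(2)-1=O(q^{-1/2}).
\end{equation}

\section{Proof of Theorems \ref{geom}, \ref{pairs} and Corollary \ref{law}}

\subsection{Proof of Theorem \ref{geom}}

If $H$ is a torus, then $K_1=k(x)$ and $K_2=k(y)$ are independent over $K_0=k$, and the result is clear. Otherwise we adopt the notation of Section 2.2 and argue by induction on the semisimple rank. Applying the theorem to $L$ over an algebraic closure of $R$, we find that $\kappa/\kappa_0$ is regular and
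\begin{equation}\label{ind}
\kappa_1\cap\kappa_2=\kappa_0,\qquad\kappa\kappa_1^\sep\cap\kappa\kappa_2^\sep=\kappa\kappa_0^\sep.
\end{equation}

(i) Let $F\in k[H^2]\cap K_1\cap K_2$. Under the embedding of Lemma \ref{degen}, $F$ is a constant lying in $\kappa_2$, and its residue lies in $\kappa_1$. So $F\in\kappa_0=k(Y)$. Since $F$ is regular on $\tilde X$, Lemma \ref{hits} shows that it has no pole along any divisor of $Y$. By Lemma \ref{simply} it is constant on $\bar Y$, and so $F\in K_0$.

Now let $f$ be any non-zero element of $K_1\cap K_2$. Lemma \ref{divs} applies to each component of the divisor of $f$. Hence $f$ is an element of $K_0$ times a unit $\mu'(x)\mu(y)$, where $\mu,\mu'$ are characters of $H$. This unit is constant on the generic fibres of $\pi_1$ and $\pi_2$, so $\mu=\mu'=1$. This proves (i).

As $K_1$ and $K_2$ are algebraically closed in $K$, so is $K_0$. Also $K/K_0$ is separable by Lemma \ref{smooth}, and hence regular.

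(ii) Put $E=KK_1^\sep\cap KK_2^\sep$, a Galois extension of $K$. Call a prime divisor \emph{horizontal} if its valuation is trivial on $K_0$. By (i) and Lemma \ref{divs}, the valuation of a horizontal divisor of $H^2$ is trivial on $K_1$ or on $K_2$. Therefore
\begin{equation}\label{unram}
E/K\ \hbox{ is unramified along every horizontal divisor of }H^2.
\end{equation}

We next show that $E\subseteq\kappa\kappa_0^\sep$. We have $E=KE_2$ for a Galois extension $E_2/K_2$. Put $\hat\kappa=\kappa((\eps))$, embed $K$ in $\hat\kappa$ by Lemma \ref{degen}, and let $J\supseteq K_1$ be the closed subfield given there. The extension $\hat\kappa/J$ has ramification index 1 and regular residue field extension $\kappa/\kappa_1$. So, passing to maximal unramified extensions, any finite separable extension of $J^\ur$ inside $\hat\kappa^\ur$ has ramification index and residue degree 1, and is trivial. Thus $J^\sep$ and $\hat\kappa^\ur$ are linearly disjoint over $J^\ur$, and
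\[
\hat\kappa J^\sep\cap\hat\kappa^\ur=\hat\kappa J^\ur.
\]
The left side contains $E_2$, because $E_2\subseteq KK_1^\sep$ and $E_2\subseteq\kappa_2^\sep$. Taking residue fields gives $E_2\subseteq\kappa\kappa_1^\sep$. By (\ref{ind}), $E_2\subseteq\kappa\kappa_0^\sep$.

Returning to the original inclusion $K\subseteq\kappa$, we conclude that $\kappa E=\kappa E_2=\kappa E_0$ for a Galois extension $E_0$ of $\kappa_0=k(Y)$. By Lemma \ref{hits}, above each horizontal divisor of $Y$ there is a horizontal divisor of $\tilde X$ along which $\pi$ is generically smooth. The extension $\kappa E/\kappa$ is unramified there by (\ref{unram}), as $\tilde X\to H^2$ is \'etale. Hence $E_0/\kappa_0$ is unramified along all horizontal divisors of $Y$. Lemma \ref{simply} now gives $E_0\subseteq\kappa_0K_0^\sep$, so that
\begin{equation}\label{almost}
\kappa E=\kappa K_0^\sep.
\end{equation}

Finally let $M=\kappa\cap E$. The construction of $\tilde X$ shows that $M\subseteq K\,k(y)^\sep$. The move $\tau_1$ is an automorphism of $K$ over $K_1$. Extend it to $K^\sep$ so that it fixes $K_1^\sep$ pointwise. It then stabilizes every field between $K$ and $KK_1^\sep$, and so $M\subseteq K\,k(xy)^\sep$ as well. As $y$ and $xy$ are independent and generate $K$, this forces $M=K$. Thus ${\rm Gal}(\kappa E/\kappa)\cong{\rm Gal}(E/K)$, and (\ref{almost}) yields $E=KK_0^\sep$. \qed

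\subsection{Chains and expansion}

Let $X_H\subseteq H^2$ be the set of pairs of regular semisimple elements. Reading the indices of the maps $\pi_j$ modulo 2, let $X_n$ be the variety of \emph{chains} $(\bx_0,\dots,\bx_n)\in X_H^{n+1}$ with $\pi_j(\bx_{j-1})=\pi_j(\bx_j)$ for all $j$. It is an open subset of a torus bundle over $X_{n-1}$. So $X_n$ is irreducible, and so is the variety of chains with a given initial point.

\begin{propo}\label{chains}
Let $(\bx_0,\dots,\bx_n)$ be the generic chain, with $n$ sufficiently large. Then $\bx_0$ and $\bx_n$ are independent generic points of the generic fibre of the commutator map, and the variety of chains joining them is geometrically irreducible.
\end{propo}

\begin{proof}
Let $O(\bx_0)$ be the closure of the set of end points of all chains starting at $\bx_0$. The closures obtained from the chains of length $n$ are irreducible and increase with $n$, so they equal $O(\bx_0)$ for large $n$. Clearly $O(\bx_0)$ depends only on $\pi_1(\bx_0)$, and also only on $\pi_2(\bx_0)$. Its field of definition is therefore contained in the perfect closures of both $K_1$ and $K_2$. By Theorem \ref{geom}(i), it is contained in that of $K_0$. Since $O(\bx_0)$ contains $\bx_0$, it is the whole generic fibre. This proves the first assertion.

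Let $k'$ be an algebraic closure of $k(\bx_0)$. For large $n$, let $M_n$ be the separable closure of $k'(\bx_n)$ in $k'(\bx_1,\dots,\bx_n)$, and let $d_n=[M_n:k'(\bx_n)]$. We must show that $d_n=1$ eventually. Let $N_n$ be the separable closure of $k'(\pi_{n+1}(\bx_n))$ in $k'(\bx_1,\dots,\bx_n)$. Since the generic fibre of $\pi_{n+1}$ is geometrically integral,
\[
k'(\bx_n)N_n\subseteq M_n,\qquad M_{n+1}=k'(\bx_{n+1})N_n,\qquad [k'(\bx_n)N_n:k'(\bx_n)]=d_{n+1}.
\]
Hence $d_{n+1}\le d_n$. Once the degrees have stabilized, $M_n=k'(\bx_n)N_{n-1}=k'(\bx_n)N_n$. So $M_n$ defines an irreducible, generically \'etale cover of the generic fibre over $k'$ which is a pullback along both $\pi_1$ and $\pi_2$. Specialization gives such a cover, of the same degree, over an algebraic closure of $K_0$. Purely inseparable extensions do not affect \'etale covers, so Theorem \ref{geom}(ii) gives $d_n=1$.
\end{proof}

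The varieties $X_n$ come from schemes over $\ZZ$, and the conclusion of the proposition is a constructible condition. So a value of $n$ that works in characteristic 0 works in all but finitely many characteristics. Treating the others one at a time, we can choose $n$ to depend only on the root datum of $H$.

Now let $H$ be defined over $\FF_q$. In the next result the constants depend only on its root datum.

\begin{propo}\label{mix}
Let $\bx$ be uniform in $H(q)^2$, and let $\bx'$ be uniform among the pairs in $H(q)^2$ having the same commutator as $\bx$. Let $B_1,B_2\subseteq H(q)^2$ be disjoint sets, where $B_i$ is a union of fibres of $\pi_i$. Then
\[
\Pr(\bx\in B_1,\ \bx'\in B_2)=O(q^{-\delta}).
\]
\end{propo}

\begin{proof}
Let $A_1,A_2,A_0$ be the operators on $L^2(H(q)^2)$ that average over the fibres of $\pi_1$, of $\pi_2$ and of the commutator map. They are orthogonal projections, and $A_0A_i=A_iA_0=A_0$. Put $A=A_1A_2A_1$, and take $n=2m+1$ as in Proposition \ref{chains}.

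The operator $A^m$ describes $n$ steps of a random walk. A uniform element of $H(q)$ is regular semisimple with probability $1-O(1/q)$, and every maximal torus has $q^{\dim T}(1+O(1/q))$ rational points. So if the walk has a uniform starting point, its path is within $O(1/q)$, in total variation, of a uniform element of $X_n(\FF_q)$. Now apply the Lang--Weil estimate \cite{LW} to the fibres of the end point map on $X_n$, and to those of the commutator map. Outside proper closed subsets of bounded degree, these fibres are geometrically irreducible of constant dimension, by Proposition \ref{chains} and Theorem \ref{geom}. It follows that the two ends of the path are within $O(q^{-1/2})$ of being distributed as $(\bx,\bx')$.

Let $f_i$ be the indicator function of $B_i$, and put $f=f_1-A_0f_1$. By the previous paragraph,
\[
\langle f,A^mf\rangle=\langle f_1,(A^m-A_0)f_1\rangle=O(q^{-1/2}).
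\]
The operator $A$ is positive, $A_1f=f$ and $\|f\|_2\le1$. So H\"older's inequality for the spectral measure gives
\[
\|A_2f\|_2^2=\langle f,Af\rangle\le\langle f,A^mf\rangle^{1/m}=O(q^{-1/2m}).
\]
Since $\langle A_2f_1,f_2\rangle=\langle f_1,f_2\rangle=0$, the probability in question is $\langle A_0f_1,f_2\rangle=-\langle A_2f,f_2\rangle$, and the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{pairs}}

We may assume that $q$ is large. Let $T_G$ be a maximally split maximal torus of $G$, and let $H$ be the quotient of $G\times T_G$ by the scheme-theoretic centre of $G$, embedded diagonally. Then $H'=G$, and the character group of $H$'s maximal torus modulo the root lattice is isomorphic to $X^*(T_G)$. So $H$ satisfies $(*)$. Put $Z=Z(H)(q)$ and $\Gamma=G(q)Z$. Then $\Gamma/Z=S$, and $\Gamma$ has bounded index $|Z(G(q))|$ in $H(q)$. For $\bx,\bx'\in\Gamma^2$, write $\bx\sim\bx'$ if their images in $S^2$ lie in the same orbit of $\langle\tau_1,\tau_2\rangle$. Both moves preserve the commutator.

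Call $x\in\Gamma$ \emph{good} if $C_\Gamma(x)=\langle x\rangle Z$. There is a maximal torus $T_0$ of $G$ for which $T_0(q)/Z(G(q))$ is cyclic. For the classical types, take the torus corresponding to a cyclic maximal torus of order $q^j\pm1$ in the associated general linear, unitary, symplectic or special orthogonal group. For the types $G_2$, $^3\!D_4$, $F_4$, $E_6$, $^2\!E_6$, $E_7$, $E_8$, take the cyclic tori whose orders are the values at $q$ of the cyclotomic polynomials $\Phi_6$, $\Phi_{12}$, $\Phi_{12}$, $\Phi_9$, $\Phi_{18}$, $\Phi_1\Phi_7$, $\Phi_{30}$ (see \cite{DF}). Every regular element of $T_0(q)$ that generates this cyclic quotient is good, and only a proportion $O(1/q)$ of $T_0(q)$ is irregular. Hence the proportion $\gamma$ of good elements in $G(q)$ satisfies $1/\gamma=O(\log q)$.

Let $\bx=(x,y)$ and $\bx'=(x',y')$ be distributed as in Proposition \ref{mix}. Colour the $\sim$-classes red and blue. Let $B_1$ be the union of the $\pi_1$-fibres through the red pairs whose first entry is good. Let $B_2$ be the union of the $\pi_2$-fibres through the blue pairs whose second entry is good. By the definition of a good element, the points of $\Gamma^2$ in any one of these fibres are equivalent. A point of $B_1\cap B_2$ would lie in $\Gamma^2$ and have both colours, so $B_1$ and $B_2$ are disjoint. Applying Proposition \ref{mix} and averaging over all colourings, we get
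\begin{equation}\label{cage}
\Pr(\bx,\bx'\in\Gamma^2,\ x\hbox{ and }y'\hbox{ good},\ \bx\not\sim\bx')=O(q^{-\delta_0})
\end{equation}
for some $\delta_0\in(0,1)$ depending only on $r$.

Next we show that most pairs are a few moves away from having a good entry. Let $N=\lfloor q^{\delta_0/3}\rfloor$. In a maximal torus of $G$, the number of elements with central $j$th power is $O(j^r)$. So all but a proportion $O(N^2/q)$ of the elements $y\in G(q)$ have $y^j$ non-central for $0<j<N$. Fix such an element $y$, and let $f$ be the indicator function of the set of good elements of $G(q)$. This is a class function, so by (C1), for $0\le i<j<N$,
\[
\EE_x\,f(y^ix)f(y^jx)=\sum_\chi|\langle f,\chi\rangle|^2\,\frac{\chi(y^{j-i})}{\chi(1)}=\gamma^2+O(\gamma q^{-1/2}).
\]
By Chebyshev's inequality, the proportion of $x$ for which none of $x,yx,\dots,y^{N-1}x$ is good is $O((N^{-1}+q^{-1/2})/\gamma)$. The same holds with the roles of $x$ and $y$ interchanged, and with $\Gamma$ in place of $G(q)$.

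Each pair $(\tau_2^i\bx,\tau_1^j\bx')$ has the same distribution as $(\bx,\bx')$. Summing (\ref{cage}) over $0\le i,j<N$, we obtain
\[
\eta:=\Pr(\bx,\bx'\in\Gamma^2,\ \bx\not\sim\bx')=O\Big(N^2q^{-\delta_0}+\frac{\log q}{N}\Big)=O(q^{-\delta}).
\]
Let $n_w$ and $n_w^*$ be the numbers of pairs with commutator $w$ in $H(q)^2$ and in $\Gamma^2$. Let $e_w$ be the number of the latter that lie outside a largest $\sim$-class. Then $\sum_we_wn_w^*/n_w\le\eta|H(q)|^2$. Separating the terms according to whether $n_w^*>\eta^{1/2}n_w$, we find that
\[
\sum_we_w\le2\eta^{1/2}|H(q)|^2=O(q^{-\delta}|\Gamma|^2).
\]

Let $\cU$ be the set of generating pairs of $S$ whose $\langle\tau_1,\tau_2\rangle$-orbit contains more than half of the pairs with the same commutator. A random pair generates $S$ with probability $1-O(1/q)$ \cite{LSp}. So by the last estimate, $|\cU|=(1-O(q^{-\delta}))|S|^2$. The final assertion of the theorem holds by construction. The set $\cU$ is invariant under $\Aut(S)$, under $\tau_1$ and $\tau_2$, and under interchange of the two entries. Hence it is invariant under $\Aut(F_2)$.

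Interchanging the entries inverts the commutator, and a generating pair is Nielsen equivalent to all its conjugates. So (ii) implies (i). The converse is Nielsen's theorem that every automorphism of $F_2$ maps the commutator of the generators to a conjugate of itself or of its inverse. \qed

\subsection{Proof of Corollary \ref{law}}

By (\ref{nu}), the commutator of a uniform pair is within $O(q^{-1/4})$ of uniform on $G(q)$. So by Markov's inequality, for all but a proportion $O(q^{-\delta})$ of the elements $w$, the set $\cU$ contains a proportion $1-O(q^{-\delta})$ of the pairs with commutator $w$. These pairs of $\cU$ are all equivalent, which gives (i).

The regular semisimple classes cover a proportion $1-O(1/q)$ of $G(q)$, and each has size $|G(q)|q^{-r}(1+O(1/q))$. So the commutators of pairs in $\cU$ occupy at least $(1-O(q^{-\delta}))q^r$ classes. Part (ii) now follows from (C4) and Theorem \ref{pairs}. \qed

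\section{Surface groups}

We now prove Theorem \ref{surf}. In this section $r\ge2$, $q$ is large, and all variables range over $G(q)$. We work with tuples in $G(q)$, and call two of them \emph{equivalent} if their images in $X$ lie in the same orbit of $\cM$.

Besides the moves $\tau_1,\tau_2$ on the individual handles $(a_i,b_i)$, we use just one identity. For any $c,a,b$, with $d=ca^{-1}$, we have
\begin{equation}\label{slide}
c\,[a,b]=(aca^{-1})\,[a^d,\,d^{-1}b].
\end{equation}
The substitution $(c,a,b)\mapsto(aca^{-1},a^d,d^{-1}b)$ fixes $d$, so it is invertible; geometrically it is a Dehn twist.

Taking $s=\frac12+\frac2{5r}$ in (C3) and using (C2), we get
\begin{equation}\label{zeta}
\zeta(1)-1=O(q^{-r/2+2/5}),\qquad\zeta(2)-1=O(q^{-r-3/5}).
\end{equation}
Hence, by (\ref{nu}) and (C4), for every $z\in G(q)$,
\begin{equation}\label{marg}
\EE_{a,b}\big(\nu([a,b]^{-1}z)-1\big)^2\le k(G(q))(\zeta(2)-1)=O(q^{-3/5}).
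\end{equation}
Define
\[
\mu_w(u)=|\{v:[u,v]=w\}|,\qquad m(w,\tilde w,h)=\EE_u\,\mu_w(u)\mu_{\tilde w}(uh).
\]

\begin{lemma}\label{var}
$\EE_{w,\tilde w,h}(m(w,\tilde w,h)-1)^2=O(q^{-r-1/5})$.
\end{lemma}

\begin{proof}
We have $\EE\,m=1$ and $\EE\,m^2=\EE_t\,\varphi(t)^2$, where $\varphi(t)=\EE_{w,u}\,\mu_w(u)\mu_w(tu)$. The equation $[u,v]=[tu,v']$ is equivalent to $tu^v=(tu)^{v'}$. By the orthogonality relations,
\[
\varphi(t)=\EE_{u,v}\sum_\chi\chi(tu^v)\overline{\chi(tu)}=\sum_\chi\frac{|\chi(t)|^2}{\chi(1)^2}.
\]
So $\EE(\varphi-1)=\zeta(2)-1$. The central elements $t$ contribute $O(q^{2r-\dim G})=O(q^{-2r})$ to $\EE(\varphi-1)^2$. By (C1), the restriction of $|\chi|^2$ to the non-central elements has $L^2$-norm $O(q^{-1/2}\chi(1))$ for $\chi\ne1$. By the triangle inequality these elements contribute $O(q^{-1}(\zeta(1)-1)^2)$. Now apply (\ref{zeta}).
\end{proof}

For $z\in G(q)$, let $X_z$ be the set of all $(a_1,b_1,a_2,b_2)$ with $[a_1,b_1][a_2,b_2]=z$. Apply (\ref{slide}) with $(c,a,b)=(a_1^{b_1},a_2,b_2)$. This gives an automorphism of the free group which fixes the word $[a_1,b_1][a_2,b_2]$ and replaces $(a_1,b_1)$ by $(a_1,b_1a_2^{-1})$. We call it the \emph{slide}; it permutes $X_z$. The number of points of $X_z$ whose first handle it changes from $(a,b)$ to $(a,b')$ is
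\[
N_a(b,b')=\mu_{[a,b]^{-1}z}(b'^{-1}b).
\]
Since the slide is a bijection,
\begin{equation}\label{col}
\EE_b\,N_a(b,b')=\nu([a,b']^{-1}z).
\end{equation}
Put $M_a(b,\tilde b)=\EE_{b'}N_a(b,b')N_a(\tilde b,b')$.

\begin{lemma}\label{codeg}
$\EE_{a,b,\tilde b}\,|M_a(b,\tilde b)-1|=O(q^{-1/10})$, uniformly in $z$.
\end{lemma}

\begin{proof}
We have $M_a(b,\tilde b)=m(w,\tilde w,h)$, where
\[
w=[a,b]^{-1}z,\qquad\tilde w=[a,\tilde b]^{-1}z,\qquad h=b^{-1}\tilde b.
\]
Put $c=a^b$. Call $(a,b,\tilde b)$ \emph{typical} if $a$ and $h$ are regular semisimple and, in each fundamental module of $G$, the diagonal entries of $a$ and $c$ differ at every extremal weight of the torus $C_G(h)$. For fixed $h$ this is an open condition of bounded degree on $(a,b)$. It is non-empty, as one sees for each weight by taking $a$ in the torus and $b$ in its normalizer. So a triple is typical with probability $1-O(1/q)$.

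We claim that $O(q^r)$ typical triples give rise to any one value of $(w,\tilde w,h)$. This value determines $[c,h]=w\tilde w^{-1}$ and $a^{-1}c=zw^{-1}$. So, given one such triple, any other has $(ta,tc)$ in place of $(a,c)$ for some $t\in C_G(h)$. Since $ta$ and $tc$ are conjugate, $t$ satisfies the equations $\chi_i(ta)=\chi_i(tc)$, where $\chi_1,\dots,\chi_r$ are the traces on the fundamental modules.

These equations have finitely many solutions in the torus. Otherwise, a place at infinity of a curve of solutions gives a non-zero cocharacter $\lambda$, which records the pole orders of the characters of the torus. Choose simple roots $\alpha_1,\dots,\alpha_r$ making $\lambda$ dominant, and choose $i$ with $\langle\alpha_i,\lambda\rangle>0$. In $\chi_i(ta)-\chi_i(tc)$, the term of highest weight has a non-zero coefficient and a strictly larger pole order than every other term, which is a contradiction. By B\'ezout's theorem there are $O(1)$ choices for $t$. Each leaves $O(q^r)$ choices for $b$, and the claim follows.

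By the claim and Lemma \ref{var}, the typical triples contribute $O(q^{-1/5})$ to $\EE(M-1)^2$. As $M\ge0$, it follows that $\EE\max(1-M,0)=O(q^{-1/10})$. On the other hand, (\ref{col}) and (\ref{marg}) give $\EE\,M=\EE_{a,b'}\,\nu([a,b']^{-1}z)^2=1+O(q^{-3/10})$. Together these prove the lemma.
\end{proof}

\begin{propo}\label{two}
For every $z\in G(q)$, all but a proportion $O(q^{-\delta})$ of the points of $X_z$ are related to one another by the slide, the moves $\tau_1,\tau_2$ on the two handles, and multiplication of entries by central elements.
\end{propo}

\begin{proof}
By (\ref{marg}), $|X_z|=(1+O(q^{-\delta}))|G(q)|^3$, and each handle of a uniform point of $X_z$ is within $O(q^{-\delta})$ of uniform on $G(q)^2$. So with probability $1-O(q^{-\delta})$ both handles map into the set $\cU$ of Theorem \ref{pairs}. In that event the class of the point under our moves depends only on $w=[a_1,b_1]$. Call this class $\Lambda(w)$, and define $\Lambda$ arbitrarily at the remaining elements $w$.

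Let $f:G(q)\to\{0,1\}$ be any function of $\Lambda$. Since the slide preserves classes,
\begin{equation}\label{inv}
\EE_{a,b,b'}\,N_a(b,b')\,\big|f([a,b])-f([a,b'])\big|=O(q^{-\delta}).
\end{equation}
Put
\[
\theta(a)=\EE_bf([a,b]),\qquad\psi_a(b)=f([a,b])-\theta(a),\qquad\Psi_a(b')=\EE_b\,N_a(b,b')\psi_a(b).
\]
As $\psi_a$ has mean zero and $|\psi_a|\le1$, Lemma \ref{codeg} gives
\[
\EE\,\Psi_a(b')^2=\EE\,(M_a(b,\tilde b)-1)\psi_a(b)\psi_a(\tilde b)=O(q^{-1/10}).
\]
By (\ref{inv}), (\ref{col}) and (\ref{marg}), $\EE|\Psi_a(b')-\psi_a(b')|=O(q^{-\delta})$. Therefore
\[
\EE_{a,b}\,|f([a,b])-\theta(a)|=O(q^{-\delta}).
\]
Since $[ba,b]=[a,b]$, the same estimate holds with $\theta(ba)$ in place of $\theta(a)$. But $a$ and $ba$ are independent. So $\theta$, and hence $f([a,b])$, is within $O(q^{-\delta})$ of a constant in $L^1$.

Averaging over all choices of $f$, we see that $\Lambda([a,b])=\Lambda([a',b'])$ with probability $1-O(q^{-\delta})$ for independent uniform pairs $(a,b)$ and $(a',b')$. The result follows.
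\end{proof}

\vspace{2mm}
\noindent{\bf Proof of Theorem \ref{surf}}

\vspace{2mm}
Implied constants may now depend also on $g$ and $n$. Take a uniform solution in $\prod_jC_j\times G(q)^{2g}$ of the equation defining $X$, and write $\mathbf c=(c_1,\dots,c_n)$. The estimate for $|X_z|$ holds for every $z$, so $\mathbf c$ is within $O(q^{-\delta})$ of uniform on $\prod_jC_j$.

For $i=1,\dots,g-1$ in turn, resample the handles $i$ and $i+1$ uniformly, keeping the product of their commutators fixed. Each step preserves the uniform distribution. By Proposition \ref{two}, it changes the equivalence class with probability $O(q^{-\delta})$. By (\ref{marg}), step $i$ makes the $i$th handle within $O(q^{-\delta})$ of uniform, whatever has happened before.

So at the end, up to an error $O(q^{-\delta})$, the first $g-2$ handles are uniform and the last two are uniform subject to the equation. This distribution depends on the starting point only through $\mathbf c$. Hence there is a function $\Lambda(\mathbf c)$ which gives the class of a uniform solution with probability $1-O(q^{-\delta})$. We also see that, given $\mathbf c$, the pair $(a_1,b_1)$ is within $O(q^{-\delta})$ of uniform.

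Now apply (\ref{slide}) with $(c,a,b)=(c_j\cdots c_n,a_1,b_1)$. This gives an element of $\cM$ which fixes $c_1,\dots,c_{j-1}$ and conjugates each of $c_j,\dots,c_n$ by $a_1$. So conjugating $c_j,\dots,c_n$ by one independent uniform element changes $\Lambda(\mathbf c)$ with probability $O(q^{-\delta})$. Doing this for $j=1,\dots,n$ replaces $\mathbf c$ by an independent uniform element of $\prod_jC_j$. Thus $\Lambda$ takes a single value with probability $1-O(q^{-\delta})$, and this value is the required orbit.

Finally, the image of $(a_1,b_1)$ generates $S$ with probability $1-O(q^{-\delta})$. Since $\cM$ preserves the subgroup generated by a tuple, every tuple in the orbit generates $S$. \qed

\begin{thebibliography}{99}

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Markoff triples and strong approximation, {\it C. R. Math. Acad. Sci. Paris} {\bf 354} (2016), 131--135; Markoff surfaces and strong approximation: 1, arXiv:1607.01530.

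\bibitem{Ch} W. Y. Chen, Nonabelian level structures, Nielsen equivalence, and Markoff triples, {\it Ann. of Math.} {\bf 199} (2024), 301--443.

\bibitem{DF} D. I. Deriziotis and A. P. Fakiolas, The maximal tori in the finite Chevalley groups of type $E_6$, $E_7$ and $E_8$, {\it Comm. Algebra} {\bf 19} (1991), 889--903.

\bibitem{DT} N. M. Dunfield and W. P. Thurston, Finite covers of random 3-manifolds, {\it Invent. Math.} {\bf 166} (2006), 457--521.

\bibitem{FG} J. Fulman and R. M. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, {\it Trans. Amer. Math. Soc.} {\bf 364} (2012), 3023--3070.

\bibitem{GS} S. Garion and A. Shalev, Commutator maps, measure preservation, and $T$-systems, {\it Trans. Amer. Math. Soc.} {\bf 361} (2009), 4631--4651.

\bibitem{Gl} D. Gluck, Sharper character value estimates for groups of Lie type, {\it J. Algebra} {\bf 174} (1995), 229--266.

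\bibitem{Go} W. M. Goldman, Ergodic theory on moduli spaces, {\it Ann. of Math.} {\bf 146} (1997), 475--507.

\bibitem{SGA2} A. Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{GLLS} R. M. Guralnick, M. W. Liebeck, F. L\"ubeck and A. Shalev, Zero-one generation laws for finite simple groups, {\it Proc. Amer. Math. Soc.} {\bf 147} (2019), 2331--2347.

\bibitem{GP} R. M. Guralnick and I. Pak, On a question of B. H. Neumann, {\it Proc. Amer. Math. Soc.} {\bf 131} (2003), 2021--2025.

\bibitem{Ko} J. Koll\'ar, Fundamental groups of rationally connected varieties, {\it Michigan Math. J.} {\bf 48} (2000), 359--368.

\bibitem{LaS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, {\it J. Algebra} {\bf 32} (1974), 418--443.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, {\it Amer. J. Math.} {\bf 76} (1954), 819--827.

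\bibitem{LSp} M. W. Liebeck and A. Shalev, Simple groups, probabilistic methods, and a conjecture of Kantor and Lubotzky, {\it J. Algebra} {\bf 184} (1996), 31--57.

\bibitem{LSd} M. W. Liebeck and A. Shalev, Character degrees and random walks in finite groups of Lie type, {\it Proc. London Math. Soc.} {\bf 90} (2005), 61--86.

\bibitem{LSf} M. W. Liebeck and A. Shalev, Fuchsian groups, finite simple groups and representation varieties, {\it Invent. Math.} {\bf 159} (2005), 317--367.

\bibitem{Liv} C. Livingston, Stabilizing surface symmetries, {\it Michigan Math. J.} {\bf 32} (1985), 249--255.

\bibitem{Lub} A. Lubotzky, Dynamics of $\Aut(F_n)$ actions on group presentations and representations, in {\it Geometry, rigidity, and group actions}, Univ. Chicago Press, 2011; arXiv:1109.0155.

\bibitem{MaW} J. March\'e and M. Wolff, The modular action on $PSL_2({\mathbb R})$-characters in genus 2, {\it Duke Math. J.} {\bf 165} (2016), 371--412.

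\bibitem{Mar} D. E. Martin, Markoff triples and Nielsen equivalence in $SL_2(\FF_p)$, preprint, 2025.

\bibitem{MW} D. McCullough and M. Wanderley, Nielsen equivalence of generating pairs of $SL(2,q)$, {\it Glasgow Math. J.} {\bf 55} (2013), 481--509.

\bibitem{PX} D. Pickrell and E. Z. Xia, Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces, {\it Comment. Math. Helv.} {\bf 77} (2002), 339--362.

\bibitem{RR} S. Ramanan and A. Ramanathan, Projective normality of flag varieties and Schubert varieties, {\it Invent. Math.} {\bf 79} (1985), 217--224.

\bibitem{St} R. Steinberg, Regular elements of semisimple algebraic groups, {\it Publ. Math. IHES} {\bf 25} (1965), 49--80.

\bibitem{Tao} T. Tao, Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets, {\it Contrib. Discrete Math.} {\bf 10} (2015), 22--98.

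\end{thebibliography}

\end{document}
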